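\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\mathbb{Z}[\tfrac12]}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\rf}{\mathbf{r}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diag}{\operatorname{diag}}

\title{Lagrangian embeddings after inverting two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, once $2$ is inverted, Gromov's condition $b_1>0$ is the only symplectic restriction on the homotopy type of a closed Lagrangian submanifold of $\C^n$, $n\ge 6$. Every closed connected totally real $n$-manifold in $\C^n$ with $b_1>0$ receives a map from an embedded Lagrangian which is an isomorphism on $\pi_1$ and on all $\pi_j\otimes\Zh$, $j\ge2$. For orientable manifolds this holds also for $n=5$, and it fails for $n=3,4$. Our examples include Lagrangians of vanishing Maslov class with the rational homotopy type of a torus, of a hyperbolic manifold, or of $S^1\times S^{n-1}$.
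\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection*{Homotopy types of Lagrangian submanifolds}
This paper concerns the question of which homotopy types are realized by closed Lagrangian submanifolds of $\C^n$, see \cite{ALP,Fukaya}. Two restrictions apply to all of them. A Lagrangian is totally real, and the existence of a totally real embedding is a matter of differential topology \cite{Gpdr,Audin}. Moreover, by Gromov's theorem \cite{Gromov} its Liouville class is non-zero, so its first Betti number is positive.

Holomorphic curves give much more for special classes of manifolds. Viterbo and Eliashberg showed that for $n>2$ a closed Lagrangian in $\C^n$ has no metric of negative curvature \cite{EGH}. Fukaya and Irie showed that if it is aspherical and spin, then it contains a loop of Maslov index $2$ whose centralizer has finite index in the fundamental group \cite{Fukaya,Irie}. Their proof uses only real coefficients, which might suggest that already the rational homotopy type of a Lagrangian is strongly constrained. On the flexible side, Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} combined the theory of Lagrangian caps \cite{EM} with Lagrangian surgery \cite{Polterovich} to embed many manifolds of the form $Y\#(S^1\times S^{n-1})$; see also \cite{Yoshiyasu}. These constructions enlarge both the fundamental group and the rational cohomology of $Y$.

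We prove that in high dimensions no restriction beyond the first two survives rationalization, and that it is enough to invert the prime $2$. Call a map of connected complexes an \emph{equivalence away from $2$} if it induces isomorphisms on $\pi_1$ and on $\pi_j\otimes\Zh$ for all $j\ge2$. Equivalently, it induces isomorphisms on $\pi_1$ and on the $\Zh$-homology of the universal covers. Such a map is an isomorphism on cohomology with coefficients in any local system of $\Zh$-modules, and in particular on rational cohomology rings. Two spaces are \emph{equivalent away from $2$} if they are joined by a chain of such maps.

For an immersion $g$ of a closed connected $n$-manifold $Y$ into $\C^n$, let $I(g)$ be Whitney's algebraic count of double points. It lies in $\Z$ if $n$ is even and $Y$ is orientable, and in $\Z/2$ otherwise. Our main result is the following.

\begin{thm}\label{thm:main}
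Let $Y$ be a closed connected $n$-manifold, $n\ge5$, and let $g\colon Y\to\C^n$ be a totally real immersion with $I(g)=0$, for instance a totally real embedding. Let $\mu$ be its Maslov class and let $\beta\in H^1(Y;\R)$. Suppose that some loop $a$ in $Y$ satisfies
\begin{equation}\label{eq:loop}
\beta(a)>0,\qquad 5-n\le\mu(a)\le0.
\end{equation}
Then there are a closed embedded Lagrangian $L\subset\C^n$ and an equivalence away from $2$, $\psi\colon L\to Y$, such that $L$ has Maslov class $\psi^*\mu$ and Liouville class $\psi^*\beta$. If $Y$ is oriented then so is $L$, and $\psi$ has degree one.
\end{thm}

\begin{rem}
A loop with $\beta(a)>0$ and $\mu(a)=0$ exists whenever $\beta$ is not a real multiple of $\mu$. The theorem says nothing about monotone Lagrangians.
\end{rem}

Theorem \ref{thm:main} is proved in Section \ref{ssec:proofmain}. It reduces the embedding problem, up to equivalence away from $2$, to differential topology.

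\begin{cor}\label{cor:class}
Let $Y$ be a closed connected $n$-manifold, $n\ge5$. If $n=5$, assume that $Y$ is orientable or that $b_1(Y)\ne1$. Then the following are equivalent:
\begin{enumerate}
\item $Y$ is equivalent away from $2$ to a closed Lagrangian submanifold of $\C^n$;
\item $b_1(Y)>0$, and $Y$ is equivalent away from $2$ to a closed totally real $n$-dimensional submanifold of $\C^n$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:betti}
Let $n\ge6$ be even. Non-negative integers $b_0,\dots,b_n$ are the Betti numbers of a closed connected orientable Lagrangian in $\C^n$ if and only if $b_0=1$, $b_j=b_{n-j}$ for all $j$, $\sum(-1)^jb_j=0$, and $b_1>0$.
\end{cor}

\subsection*{The Maslov class and spin structures}
The Maslov class of a closed Lagrangian $L\subset\C^n$ is non-zero if $L$ has a metric of non-positive curvature \cite{Viterbo}, and it takes the value $2$ if $L$ is a torus \cite{CM}. It is also non-zero if $L$ is spin and $H^2(L;\Q)=0$, by \cite[Theorem K]{FOOO}. Li \cite{Li} recently reached the same conclusion when $L$ is spin and $\pi_2(L)=0$, and observed that his proof needs only $\pi_2(L)\otimes\R=0$. None of these statements is invariant under equivalence away from $2$.

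\begin{cor}\label{cor:maslov}
For each $n\ge5$ there are closed orientable Lagrangians in $\C^n$ with vanishing Maslov class which are equivalent away from $2$ to
\begin{enumerate}
\item $S^1\times S^{n-1}$;
\item the torus $T^n$;
\item a closed hyperbolic manifold, provided that $n$ is odd.
\end{enumerate}
\end{cor}

The Lagrangian in (1) has $H^2(L;\Q)=0$ and $\pi_2(L)\otimes\R=0$. So ``spin'' cannot be weakened to ``orientable'' in \cite[Theorem K]{FOOO}, or in the real version of Li's theorem. The corollaries are proved in Section \ref{ssec:proofcors}. In Section \ref{ssec:sharp} we show that the restrictions on the dimension and on the prime are needed:

\begin{prop}\label{prop:sharp}
Corollary \ref{cor:class} fails for orientable manifolds of dimensions $3$ and $4$. Theorem \ref{thm:main} fails in every dimension if an odd integer is inverted instead of $2$.
\end{prop}

\subsection*{Plan of the paper}
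Section \ref{sec:flex} collects the $h$-principles that we use. In Section \ref{sec:edge} we build a Lagrangian piece with loose Legendrian boundary and close it up with a cap. Shrinking a fixed piece of this kind into the tip of a cap is a technique from \cite{EEMS}. The piece used there contains a non-separating sphere after surgery. Ours is a bundle of smoothed cones over a manifold $Q$, together with one handle, and it retracts onto a complex of codimension at least two. We take $Q$ non-orientable, which makes the relevant homology classes $2$-torsion. In Section \ref{sec:block} we use this to fit the piece into a manifold which, away from $2$, looks like a tubular neighborhood of a circle. The main results are deduced in Section \ref{sec:proofs}.

\section{Lagrangian immersions and Lagrangian caps}\label{sec:flex}
We identify $T^*\R^d$ with $\C^d$ by $(x,y)\mapsto x+iy$, with symplectic form $dx\wedge dy$. The jet space $J^1\R^d=\C^d\times\R$ carries the contact form $dz-y\,dx$.

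\subsection{Framings and immersions}
By a \emph{framing} of an $n$-manifold $V$ we mean a complex trivialization of $TV\otimes\C$. Up to homotopy, framings are the same as stable complex trivializations. A totally real immersion $V\to\C^n$ induces a framing. The square of the determinant defines the Maslov class of a framing, an element of $H^1(V;\Z)$ which reduces to $w_1(V)$. If $V$ is homotopy equivalent to a circle, this class determines the framing up to homotopy.

We use the Gromov--Lees theorem in the following relative form. It is the projection of the $h$-principle for Legendrian immersions.

\begin{thm}[\cite{Gpdr,Lees}, {\cite[Chapter 16]{EMi}}]\label{thm:GL}
Let $V$ be a compact $n$-manifold, $X$ an exact symplectic $2n$-manifold, and $f\colon V\to X$ a map which is an exact Lagrangian immersion near $\p V$. Let $\Phi\colon TV\otimes\C\to f^*TX$ be a complex isomorphism which is induced by $df$ near $\p V$. Then $(f,\Phi)$ is homotopic, relative to a neighborhood of $\p V$, to the pair given by an exact Lagrangian immersion which is $C^0$-close to $f$.
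\end{thm}

By the Smale--Hirsch theorem, $I(g)$ depends only on the homotopy class of $dg$ among real bundle monomorphisms. If $g$ is totally real, its normal bundle is isomorphic to $TY$, and hence
\begin{equation}\label{eq:chi}
2I(g)=\pm\chi(Y)\quad\text{if $n$ is even and $Y$ is orientable.}
\end{equation}
We shall only use the vanishing of $I$, so the choice of sign convention, on which see \cite{LS}, plays no role.

\begin{lem}\label{lem:twist}
Let $g\colon Y\to\C^n$, $n\ge3$, be a totally real immersion of a closed connected $n$-manifold, with Maslov class $\mu$. For each $\xi\in H^1(Y;\Z)$ there is a Lagrangian immersion $g'$ with Maslov class $\mu+2\xi$ and $I(g')=I(g)$.
\end{lem}

\begin{proof}
Represent $\xi$ by a map $\xi\colon Y\to U(1)$ which equals $1$ outside a collar $H\times[0,1]$ of a closed hypersurface, and put $D=\diag(\xi,1,\dots,1)$. Theorem \ref{thm:GL} gives $g'$ with framing homotopic to $D\circ dg$. Its Maslov class is $\mu+2\xi$.

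By Whitney's theorem $H$ immerses in $\R^{2n-3}$, so the collar immerses in $0\times\C^{n-1}$. The Stiefel manifold of $n$-frames in $\R^{2n}$ is $(n-1)$-connected, so any two real monomorphisms over the collar are homotopic. Hence $dg$ is homotopic to a real monomorphism $\Phi$ which takes values in $0\times\C^{n-1}$ over the collar. Then $D\circ dg\simeq D\circ\Phi=\Phi\simeq dg$.
\end{proof}

\subsection{Loose Legendrians and caps}
If $(\Omega,\ker\alpha)$ is a contact manifold, we give $\Omega\times T^*B$ the contact structure $\ker(\alpha-p\,dq)$. Changing $\alpha$ amounts to rescaling $p$. So a contactomorphism of $\Omega$ lifts to one of $\Omega\times T^*B$ which preserves $\Omega\times B$.

A connected Legendrian of dimension $d+1\ge2$ is \emph{loose} \cite{Murphy} if, in some open subset of the ambient manifold, it is the product of a zigzag in a $3$-dimensional Darboux cube with the zero section of a box $\{|q|,|p|<\rho\}\subset T^*\R^d$, where $\rho$ is large compared with the cube. Since $T^*\R^d$ contains boxes of every size, we have:

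\begin{lem}\label{lem:loose}
Suppose that a connected Legendrian meets an open set of the form $\Omega^3\times T^*B$, $\dim B\ge1$, in $\kappa\times B$, where the Legendrian curve $\kappa$ contains a zigzag. Then it is loose.\qed
\end{lem}

In the Lagrangian projection of a Legendrian curve in $\R^3$, inserting a small zigzag adds a small loop. The two kinds of zigzag put the loop on the two sides of the curve \cite{Etnyre}.

A \emph{negative end} of an exact symplectic manifold $(X,\lambda)$ is an end identified, together with $\lambda$, with the negative half of the symplectization of a closed contact manifold. We need the following theorem of Eliashberg and Murphy, in dimensions where it has no hypothesis on the Gromov width.

\begin{thm}[{\cite[Theorem 2.3]{EM}}]\label{thm:caps}
Let $X$ be a simply connected Liouville manifold of dimension $2n>6$ with a negative end. Let $f_0$ be an exact self-transverse Lagrangian immersion of a connected manifold into $X$, with finitely many double points, which is cylindrical at the negative end over a connected loose Legendrian. If $I(f_0)=0$, then $f_0$ is joined to an exact Lagrangian embedding by a compactly supported Hamiltonian regular homotopy.
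\end{thm}

\section{Lagrangians with a conical edge}\label{sec:edge}
In this section and the next we fix integers $k\ge2$ and $m\ge1$, and put $n=k+m+2$.

\subsection{A bundle of cones and its smoothing}\label{ssec:cone}
Let $\rf$ denote the reflection in the first coordinate, acting on $S^m\subset\R^{m+1}$, on $\R^k$, or complex linearly on $\C^k$. Let $\sigma$ act on $\wt Q=\R\times S^m$ by $\sigma(s,v)=(s+1,\rf v)$, and put $Q=\wt Q/\sigma$. Letting $\sigma$ act trivially on the middle factors and by $\rf$ on the last ones, define
\[
O=(\wt Q\times\R\times\R^k)/\sigma,\qquad M=T^*O=(T^*\wt Q\times\C\times\C^k)/\sigma .
\]
We write points of $M$ as $(q,p,w_0,w)$ and regard $Q$ as the subset $\{p=0,\ w_0=0,\ w=0\}$.

Since $S^m\times\R\cong\R^{m+1}\setminus 0$, the manifold $O$ is open in an $\R^{n-1}$-bundle over the circle whose monodromy is a product of two reflections. This bundle is trivial. We can therefore fix an open embedding $O\subset\R^n$, and with it a symplectic embedding $M\subset\C^n$.

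Let $\lambda_M$ be the sum of $-p\,dq$ and the radial Liouville form of $\C\times\C^k$. It differs from the canonical form of $T^*O$ by an exact form, and it makes $M\setminus Q$ the symplectization of the boundary of
\[
W=\{|p|^2+|w_0|^2+|w|^2\le1\}.
\]
Subsets invariant under its Liouville flow will be called \emph{conical}. Choose a primitive $\lambda$ of the symplectic form of $\C^n$ which equals $\lambda_M$ near $W$ and is radial at infinity. Then $X=\C^n\setminus Q$ is a simply connected Liouville manifold with negative end $W\setminus Q$.

Next let $\tau(\theta,q,u)=(\theta+\pi,q,-u)$, write $S^k=\R^k\cup\infty$, and put
\[
E=(\R\times\wt Q\times\R^k)/\langle\sigma,\tau\rangle\ \subset\ L_0=(\R\times\wt Q\times S^k)/\langle\sigma,\tau\rangle .
\]
Thus $E$ is a vector bundle over $\Sigma=\{u=0\}=S^1\times Q$, and $L_0$ is the sphere bundle of $E\oplus\R$. Let $S\subset L_0$ be one fiber. Let $P\subset L_0$ be a thin regular neighborhood of $\Sigma\cup S$. Let $a_0=S^1\times\{\mathrm{pt}\}\subset\Sigma$, oriented by increasing $\theta$.

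For $A\ge0$ define $\phi_A\colon E\to M$ by
\begin{equation}\label{eq:phi}
\phi_A(\theta,q,u)=\Bigl(q,\ 0,\ e^{2i\theta}\sqrt{A+\tfrac12|u|^2},\ e^{-i\theta}u\Bigr).
\end{equation}
Then
\begin{equation}\label{eq:flux}
\phi_A^*\lambda_M=\bigl(A+\tfrac12|u|^2\bigr)d\theta-\tfrac12|u|^2d\theta=A\,d\theta .
\end{equation}
Where $w_0\ne0$, it determines $\theta$ modulo $\pi$, and then $w$ determines $u$. So $\phi_A$ is a Lagrangian embedding for $A>0$. The map $\phi_0$ collapses $\Sigma$ to $Q$ and embeds $E\setminus\Sigma$ as the cone over a connected Legendrian $\Lambda^-\subset\p W$.

For $k=2$ the fibers over $Q$ are, up to a unitary change of coordinates, the Harvey--Lawson cone and its smoothing \cite{HL}. For general $k$ they are Lagrangians of the type considered in \cite{Mironov}.

\subsection{The link of a fiber}\label{ssec:link}
We describe $O(k)$-invariant Legendrians by plane curves; compare the symmetric spinning of \cite{DRG}. If $c(s)$ is a curve in $\C$ and $z(s)$ is a primitive of $y\,dx$ along it, then
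\[
\{(c(s)v,z(s)) : v\in S^{k-1}\subset\R^k\}\subset J^1\R^k
\]
is Legendrian. We call the image of $c$ in $\C/\pm$ its \emph{profile}. The quotient $\C/\pm$ is a plane, and the integral of $y\,dx$ over a simple closed curve in it is, up to sign, the enclosed area. Our profiles will be closed curves missing the origin, or arcs which meet the origin only at their endpoints and sweep out smooth disks there. The Legendrian is embedded exactly when $z$ separates parameters with the same image in $\C/\pm$.

The Cayley transform gives an $O(k)$-equivariant contactomorphism
\[
S^{2k+1}\setminus\{(-1,0)\}\to J^1\R^k
\]
whose $\C^k$-component is $(w_0,w)\mapsto w/(1+w_0)$. Let $\Lambda_0\subset J^1\R^k$ be the image of the link of one fiber of $\phi_0$.

\begin{lem}\label{lem:eight}
The profile of $\Lambda_0$ is an immersed closed curve with one transverse double point. Its two loops bound disks $D_1$ and $D_2$ with disjoint interiors and equal areas, and the origin lies in the interior of one of them, say $D_1$.
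\end{lem}

\begin{proof}
Put $b=1/\sqrt3$. By \eqref{eq:phi} the profile is $c(\theta)=\sqrt{2/3}\,e^{-i\theta}/(1+be^{2i\theta})$, $0\le\theta\le\pi$. Writing $\zeta=e^{2i\theta}=e^{i\vartheta}$, we have
\[
\tfrac23c^{-2}=\Pi(\zeta):=\zeta(1+b\zeta)^2 .
\]
The derivative $\Pi'=(1+b\zeta)(1+3b\zeta)$ has no zero on the unit circle. The modulus $|\Pi|$ is a non-constant affine function of $\cos\vartheta$. So double points come from pairs $\zeta\ne\bar\zeta$ at which $\Pi$ is real. Now
\[
\operatorname{Im}\Pi=\sin\vartheta\,\bigl((1+2b\cos\vartheta)^2-b^2\bigr),
\]
and the only root of the second factor in $[-1,1]$ is $\cos\vartheta=(1-\sqrt3)/2$. There both $\operatorname{Im}\Pi$ and $|\Pi|$ have non-zero derivative, so the two conjugate branches cross transversely.

The profile is thus a union of two simple closed curves meeting at one point. They enclose equal areas, because the integral of $y\,dx$ over the profile is zero. Hence they are not nested. Since $c^2$ has winding number $-1$ about the origin, exactly one of them surrounds it.
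\end{proof}

Choose $0<\delta<\frac13$ such that the box $\Delta=\{|x|,|y|\le\delta\}/\pm$ lies in $\Int D_1$. Choose a radial function $\chi_1\colon\R^k\to[0,1]$ which equals $1$ near $0$ and is supported in $\{|x|<\delta\}$. Then choose $0<\eps<\delta^2$ so small that
\begin{equation}\label{eq:radial}
0<\frac{\p}{\p|x|}\bigl(|x|^2+s\chi_1(x)\bigr)<3\delta\qquad\text{for }0<|x|\le\delta,\ \ 0\le s\le2\eps .
\end{equation}
Push a thin finger from $\p D_1$ towards the origin, until the profile meets $\Delta$ exactly in the arc
\[
\{x(1+i\eta) : x^2=\eta^2+\eps,\ 0<x\le\delta\}.
\]
Do this without crossing the origin, and keep the area of $D_1$ fixed by moving another part of $\p D_1$ outwards. This is an equivariant Legendrian isotopy, so it extends to an equivariant contact isotopy. We absorb that isotopy into our chart on $S^{2k+1}$. After a translation in $z$ we then have
\begin{equation}\label{eq:finger}
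\Lambda_0\cap\{|x|,|y|\le\delta\}=\{(x,\eta x,\tfrac13\eta^3) : \eta^2=|x|^2-\eps,\ |x|\le\delta\},
\end{equation}
and the conclusions of Lemma \ref{lem:eight} still hold.

\subsection{A handle with loose boundary}\label{ssec:handle}
We now attach a Lagrangian $k$-handle along the cusp sphere $\{\eta=0\}$ of one fiber. The model is the standard one, see \cite{BST,DR}; we write it out because we need to identify the result.

Let $B\subset Q$ be an open coordinate ball. The open set $T^*B\times(\C^{1+k}\setminus0)\subset M$ is the symplectization of $S^{2k+1}\times T^*B$. So it contains the symplectization of $J^1\R^k\times T^*B$, on which
\[
\lambda_M=t\,(dz-y\,dx-p\,dq),\qquad t>0 .
\]
Here $p$ has been rescaled. In this chart the image of $\phi_0$ is the cone over $\Lambda_0\times B$.

Let $\chi_2\colon B\to[0,1]$ be a compactly supported radial function whose only critical point in $\{\chi_2>0\}$ is a non-degenerate maximum $\chi_2(0)=1$. Let $s(t)$ be a smooth function which equals $0$ for $t\le1$ and $2\eps$ for $t\ge2$, and has $s'>0$ in between. Put
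\[
G(t,x,q)=|x|^2-\eps+s(t)\chi_1(x)\chi_2(q).
\]
Replace the part of the cone that comes from \eqref{eq:finger} by the image of the hypersurface $\{\eta^2=G(t,x,q),\ |x|\le\delta\}$ under
\begin{equation}\label{eq:handle}
y=\tfrac12\eta\,G_x,\qquad p=\tfrac12\eta\,G_q,\qquad z=\tfrac13\eta^3+\tfrac12t\eta\,G_t .
\end{equation}
This changes nothing where $s\chi_1\chi_2$ vanishes identically. Call the result $K\subset M\setminus Q$.

\begin{lem}\label{lem:K}
$K$ is an embedded exact Lagrangian. It agrees with the cone over $\Lambda^-$ near $Q$, and with the cone over a connected loose Legendrian $\Lambda^+$ near infinity.
\end{lem}

\begin{proof}
Suppose that $G$, $G_x$ and $G_q$ vanish at some point. Then $x=0$ by \eqref{eq:radial}, so $s(t)\chi_2(q)=\eps$, and hence $q=0$ and $s(t)=\eps$. At this point $G_t>0$. So $0$ is a regular value of $G$, the hypersurface is smooth, and \eqref{eq:handle} is an immersion. Since $G_t\ge0$, the two points $\pm\eta\ne0$ over a given $(t,x,q)$ have different values of $z$. By \eqref{eq:radial} we have $|y|\le3\delta^2<\delta$, so the new piece misses the rest of the cone. On it
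\[
y\,dx+p\,dq=\eta^2d\eta-\tfrac12\eta G_t\,dt,\qquad\text{and so}\qquad\lambda_M=d\bigl(\tfrac12t^2\eta\,G_t\bigr).
\]
This primitive extends by zero over $K$. Thus $K$ is embedded and exact, and it is conical at both ends. The function $t$ has one critical point on the new piece, near which
\[
s(t)=(\eps+\eta^2-|x|^2)/\chi_2(q).
\]
It is non-degenerate, of index $k\le n-3$. In particular $\Lambda^+$ is connected.

It remains to prove looseness. Modify $\chi_2$ on the set $\{\chi_2>\frac34\}$, keeping its values there in $(\frac34,1]$, so that it equals $1$ on a ball $B'$. This changes $\Lambda^+$ by a Legendrian isotopy. Afterwards $\Lambda^+$ meets $J^1\R^k\times T^*B'$ in $\Lambda_1\times B'$, where $\Lambda_1$ is an invariant Legendrian sphere. Its profile agrees with that of $\Lambda_0$ outside $\Delta$. Inside $\Delta$ it consists of the two graphs
\[
y=\pm\tfrac12\sqrt{G}\,G_x,\qquad 0\le x\le\delta,\qquad G=x^2-\eps+2\eps\chi_1(x),
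\]
which meet only at the origin. So the profile is an arc from the origin to itself. It still bounds two disks $D_1$ and $D_2$, but the tip of the finger is now at the origin. The area of the finger inside $\Delta$ was $\frac23(\delta^2-\eps)^{3/2}$, and it has become
\[
\int_0^\delta\sqrt G\,G_x\,dx=\tfrac23(\delta^2-\eps)^{3/2}-\tfrac23\eps^{3/2}.
\]
The finger lies outside $D_1$. Therefore
\begin{equation}\label{eq:areas}
\area D_1-\area D_2=\tfrac23\eps^{3/2}>0 .
\end{equation}

The values of $z$ at the interior double point differ by $\pm\area D_2$. Its values at the two endpoints differ by $\pm(\area D_1-\area D_2)$. So any isotopy of the plane which is fixed near the origin and maintains $\area D_1>\area D_2$ lifts to a Legendrian isotopy of $\Lambda_1$. By \eqref{eq:areas} we may shrink $D_2$, keeping the area of $D_1$ almost fixed, until it lies in a disk of arbitrarily small area around the double point. A further isotopy inside this disk turns the loop into the projection of a zigzag.

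Multiplication of $\C^k$ by a unit complex number lifts to a contactomorphism, so we may assume that the zigzag lies where $x\ne0$. In polar coordinates,
\[
J^1(\R^k\setminus0)=J^1(0,\infty)\times T^*S^{k-1},
\]
and our Legendrian meets this set in $\kappa\times S^{k-1}$, where $\kappa$ contains a zigzag. Lemma \ref{lem:loose}, applied with the base $S^{k-1}\times B'$, shows that $\Lambda^+$ is loose.
\end{proof}

Applying the negative Liouville flow, we assume from now on that $K$ is conical near $\p W$ and outside $W$. Near $Q$, replace $\phi_0$ by the map obtained from \eqref{eq:phi} by substituting $A\rho(|u|)$ for $A$, where $\rho$ is a cut-off function with small support which equals $1$ near $0$. For small $A>0$ this turns $K\cap W$ into a compact totally real submanifold of $W$ with boundary $\Lambda^+$.

\begin{lem}\label{lem:j}
This submanifold is the image of an embedding $j\colon P\to W$ which equals $\phi_A$ near $\Sigma$. The framing induced by $j$ has Maslov index $2-k$ on $a_0$ and $0$ on loops in $\{\mathrm{pt}\}\times Q$. It extends to a framing of $L_0$.
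\end{lem}

\begin{proof}
By the proof of Lemma \ref{lem:K}, the submanifold is the disk bundle of $E$ with one $k$-handle attached. Over $B$ the construction is $O(k)$-equivariant. So the attaching sphere is the boundary of a fiber, and its normal framing is the invariant one, given by $\p_\theta$ and the $\p_{q_i}$. The manifold $P$ has the same description, the core of the handle being the rest of $S$. This gives $j$, which we can take to be equivariant near $S$.

Along $\Sigma$ the tangent planes of $\phi_A$ are $TQ\oplus ie^{2i\theta}\R\oplus e^{-i\theta}\R^k$. The squared determinant is a constant multiple of $e^{2i(2-k)\theta}$, so $a_0$ has Maslov index $2-k$. For $\theta=0$, moving $w_0$ to $0$ and rotating $i\R$ to $\R$ deforms these planes into the tangent planes of $O\subset\R^n$. So loops in $Q$ have index $0$.

The bundle $TL_0\oplus\R$ is the pull-back of $T\Sigma\oplus E\oplus\R$ under $L_0\to\Sigma$. Pulling back the framing induced by $j$ along $\Sigma$, we get a framing $\Psi$ of $L_0$. Since $P\simeq\Sigma\vee S$, it suffices to show that $\Psi$ and the framing of $j$ are homotopic over $S$. Trivialize $TL_0\oplus\R$ over $S$ as a pull-back, and trivialize $TM$ over $T^*B\times\C^{1+k}$ by the coordinates. Then $\Psi|_S$ is constant. The framing of $j$ is a map $\gamma\colon S\to GL_{n+1}(\C)$ with $\gamma(\rf x)=\rf\gamma(x)\rf^{-1}$. As $\rf$ has degree $-1$ on $S$ and $GL_{n+1}(\C)$ is connected, $[\gamma]=-[\gamma]$ in $\pi_k(U(n+1))$. This group is $0$ or $\Z$, so $[\gamma]=0$.
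\end{proof}

\subsection{An $h$-principle for manifolds containing $P$}

\begin{thm}\label{thm:hP}
Let $L$ be a closed connected $n$-manifold containing $P$. Let $F\colon L\to\C^n$ be a totally real immersion with $I(F)=0$ whose framing is homotopic over $P$ to that of $j$. Let $\beta\in H^1(L;\R)$ restrict on $\Sigma$ to a positive multiple of $[d\theta]$. Then $L$ has a Lagrangian embedding into $\C^n$ with Liouville class $\beta$ and with the same Maslov class as $F$.
\end{thm}

\begin{proof}
Put $V=L\setminus\Int P$. Since $\Sigma\cup S$ has codimension at least $2$, the manifold $V$ is connected and $\pi_1(V)\to\pi_1(L)$ is onto. In particular $V$ is orientable only if $L$ is, and a class in $H^1(L)$ is determined by its restriction to $V$.

\emph{Step 1: an immersed cap.} Deform the framing of $F$ so that it agrees near $P$ with that of $j$, continued conically across $\p W$. Theorem \ref{thm:GL} gives an exact Lagrangian immersion $f\colon V\to\C^n$ such that $j\cup f$ is a totally real immersion of $L$ with framing homotopic to that of $F$. Thus $I(j\cup f)=0$.

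Since $\dim Q<n$, we may assume that $f$ misses $Q$. Adjoin to $f$ the cone over $\Lambda^+$ in $W\setminus Q$. We get an exact Lagrangian immersion $f_0$ into $X$ which is cylindrical at the negative end, and which we may take to be self-transverse. Shrinking $j$ by the negative Liouville flow, and filling the gap with the cone over $\Lambda^+$, defines a regular homotopy of $j\cup f$. Once $j(P)$ lies in a neighborhood of $Q$ which misses $f(V)$, the double points are exactly those of $f_0$. Hence $I(f_0)=0$.

\emph{Step 2: an embedding with a conical edge.} By Lemma \ref{lem:K} and Theorem \ref{thm:caps}, a compactly supported Hamiltonian regular homotopy turns $f_0$ into an exact embedding $f_1$. In a small neighborhood of $Q$ its image is just the cone over $\Lambda^+$. There we replace this cone by the image of $K$ under the Liouville flow for a large negative time. Since $\Lambda^+$ is connected, the result is an exact Lagrangian embedding
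\[
e\colon L\setminus\Sigma\to\C^n\setminus Q .
\]
After a reparametrization, $e=\phi_0$ on $\{0<|u|\le4r\}$ for some small $r>0$. On $V$ the Maslov class of $e$ is that of $F$.

\emph{Step 3: smoothing the edge.} We argue as in the usual smoothing of a Harvey--Lawson singularity, compare \cite{Joyce}. Choose a closed $1$-form $b$ on $L$ which equals $d\theta$ on $\{|u|\le4r\}$ and represents a positive multiple of $\beta$. Choose a Weinstein neighborhood of the compact Lagrangian $e(L\setminus\{|u|<r/2\})$. Since $e$ is exact, we can fix signs so that the graph of a small closed form $\alpha$ has Liouville class $[\alpha]$.

Over the shell $\{r\le|u|\le3r\}$ the image of $\phi_A$ is, for small $A$, the graph of a closed form $\alpha_A$, and $\alpha_A\to0$ smoothly as $A\to0$. By \eqref{eq:flux} we have $\alpha_A=A\,d\theta+dh_A$, where we can take $h_A\to0$. Let $\rho$ be a function which equals $1$ for $|u|\le2r$ and is supported in $\{|u|<3r\}$. The graph of
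\[
Ab+d(\rho h_A)\quad\text{over }L\setminus\{|u|<r\}
\]
fits together with the inner part of the image of $\phi_A$ to give a Lagrangian immersion $e_A$ of $L$.

The map $e_A$ is injective on $\{|u|\le2r\}$. As $A\to0$, it converges to $e$ smoothly outside $\{|u|<r\}$, and uniformly on $L$ when $e$ is extended by $\phi_0$. The images under $e$ of $\{|u|\le r\}$ and of $L\setminus\{|u|<2r\}$ are disjoint compact sets. So $e_A$ is an embedding for small $A>0$. It has the Maslov class of $F$ and Liouville class $A[b]$. A dilation of $\C^n$ changes the latter to $\beta$.
\end{proof}

\section{A solid torus away from $2$}\label{sec:block}
We now simplify $L_0$ by surgeries in the complement of $P$.

\begin{prop}\label{prop:L2}
There is a closed connected framed $n$-manifold $L_2\supset P$ with the following properties:
\begin{enumerate}
\item the framing extends that of $j$;
\item $\pi_1(L_2)$ is infinite cyclic and generated by $a_0$, and loops in $\{\mathrm{pt}\}\times Q$ are contractible in $L_2$;
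\item the universal cover of $L_2$ has the homology of $S^{n-1}$ over every field of characteristic different from $2$.
\end{enumerate}
\end{prop}

\begin{proof}
The coordinate $\theta$ defines an infinite cyclic cover of $L_0$, which will extend over all the spaces that we construct. Write $h_*$ for the homology of these covers, at first with coefficients in $\Zh$. It is a module over $R=\Zh[t^{\pm1}]$.

The cover of $L_0$ is homotopy equivalent to the mapping torus of $\rf\times\rf$ on $S^m\times S^k$. This map acts by $+1$ on homology in degrees $0$ and $m+k=n-2$, and by $-1$ in the degrees between. Since $2$ is invertible, the Wang sequence gives
\begin{equation}\label{eq:L0}
h_i(L_0)=\Zh\ \text{ for }i=0,1,n-2,n-1,\qquad h_i(L_0)=0\ \text{ otherwise.}
\end{equation}
The complement $L_0^\circ=L_0\setminus\Sigma$ deformation retracts onto the section $\{u=\infty\}\cong S^1\times Q$. Since $k\ge2$, both $L_0^\circ$ and $L_0$ have fundamental group $\Z\times\pi_1(Q)$. The group $\pi_1(Q)$ is generated by a section $\gamma_1$ of $Q\to S^1$, together with a fiber $\gamma_2$ if $m=1$. Let $l\in\{1,2\}$ be the number of these generators. Then $h_1(L_0^\circ)=h_1(L_0)=R/(t-1)$ is generated by $\gamma_1$, and $\gamma_2$ represents zero in it.

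\emph{Surgery on circles.} Represent the $\gamma_i$ by disjoint embedded circles in $L_0^\circ\setminus S$, and give $L_0$ the framing of Lemma \ref{lem:j}. The circles have Maslov index $0$. So their normal bundles are trivial and we can do surgery on them. The obstruction in $\pi_1(U)$ to extending the stable complex trivialization over the trace $T_1$ is half the Maslov index, so it vanishes. The resulting manifold $L_1$ satisfies (1) and (2).

\emph{Surgery on $2$-spheres.} Let $T_1^\circ$ be the trace of the same surgeries on $L_0^\circ$. It has fundamental group $\Z$, so $h_2(T_1^\circ)=\pi_2(T_1^\circ)\otimes\Zh$. The module $h_2(T_1^\circ,L_0^\circ)$ is free on the cores $e_i$ of the handles. The element $(t-1)e_1$ has zero boundary in $h_1(L_0^\circ)$, and so has $e_2$ if $l=2$. After multiplication by a power of $2$, these elements are therefore the images of classes in $2\pi_2(T_1^\circ)$.

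Up to homotopy, $T_1^\circ$ is obtained from $L_1\setminus\Sigma$ by attaching $(n-1)$-cells. Since $n\ge5$ and $k+2<n$, general position lets us represent the classes by $l$ disjoint embedded $2$-spheres in $L_1\setminus(\Sigma\cup S)$. The class $w_2$ vanishes on them, because they are divisible by $2$. So their normal bundles are trivial. Surgery on them gives a manifold $L_2$ which still satisfies (2). It satisfies (1) because $\pi_2(U)=0$. We take $P$ thin enough to miss all the surgeries.

\emph{Homology.} Let $T$ be the whole cobordism from $L_0$ to $L_2$. The handle complex of $(T,L_0)$ is $R^l\to R^l$, in degrees $3$ and $2$. Up to units its differential is $(t-1)$ or $\diag(t-1,1)$. Now take coefficients in a field $\F$ of characteristic different from $2$. Then $h_*(T,L_0)$ is a single copy of $\F$, in degree $2$, and it maps isomorphically to $h_1(L_0)$. By \eqref{eq:L0},
\[
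h_i(T)=0\ \text{ for }1\le i\le n-3,\qquad h_{n-2}(T)=\F .
\]
The dual handle complex shows that $h_*(T,L_2)$ is a single copy of $\F$, in degree $n-2$. So $h_*(L_2)$ is finite-dimensional, and $h_i(L_2)=0$ for $1\le i\le n-4$.

The cover of $L_2$ is simply connected, hence orientable. Milnor's duality theorem for infinite cyclic covers with finite-dimensional homology \cite{Milnor} gives $\dim h_i(L_2)=\dim h_{n-1-i}(L_2)$. In particular $h_{n-1}(L_2)=\F$ and $h_{n-2}(L_2)=0$. Finally, the exact sequence
\[
0\to h_{n-2}(T)\to h_{n-2}(T,L_2)\to h_{n-3}(L_2)\to0
\]
begins with two one-dimensional spaces, so $h_{n-3}(L_2)=0$.
\end{proof}

Let $N\subset L_2\setminus P$ be a closed tubular neighborhood of an embedded loop homotopic to $a_0$, and put $Z=L_2\setminus\Int N$. Both inherit framings from $L_2$. The framing of $N$ has Maslov index $2-k$, and it determines a complex trivialization of the tangent bundle of $T^*N$. We identify a collar of $\p Z$ in $Z$ with a collar of $\p N=\p Z$ in $N$.

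\begin{lem}\label{lem:Z}
The identification of collars extends to an equivalence away from $2$, $\psi_Z\colon Z\to N$. It also extends to a self-transverse exact Lagrangian immersion $\iota\colon Z\to T^*N$ which induces the framing of $Z$, up to homotopy.
\end{lem}

\begin{proof}
The inclusions of $\p Z$ into $Z$ and into $N$ are isomorphisms on $\pi_1=\Z$. Since $N$ is homotopy equivalent to a circle, the extension $\psi_Z$ exists and is an isomorphism on $\pi_1$. We choose it to map the complement of the collar into the complement of the collar.

Take coefficients in a field $\F$ as above. By excision $h_*(L_2,Z)$ is a single copy of $\F$, in degree $n-1$. A regular fiber of a map $L_2\to S^1$ which is an isomorphism on $\pi_1$ lifts to a cycle that meets the lifted core of $N$ algebraically once. So $h_{n-1}(L_2)\to h_{n-1}(L_2,Z)$ is an isomorphism, and the universal cover of $Z$ is $\F$-acyclic. This holds for $\F=\Q$ and for $\F=\Z/p$ with $p$ odd, so the cover is $\Zh$-acyclic. Thus $\psi_Z$ is an equivalence away from $2$.

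The two framings give a complex isomorphism $TZ\otimes\C\to\psi_Z^*TN\otimes\C$. Along $\p Z$ it differs from $d\psi_Z$ by a sign on the normal line. Multiplying the complexified normal line by $e^{i\pi s}$, $0\le s\le1$, removes this sign. Theorem \ref{thm:GL} and a generic perturbation now give $\iota$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:proofmain}
Put $k=2-\mu(a)$ and $m=n-k-2$. By \eqref{eq:loop} we have $k\ge2$ and $m\ge1$. By Theorem \ref{thm:GL} we may assume that $g$ is a self-transverse Lagrangian immersion. Choose two disjoint embedded loops which are freely homotopic to $a$ and avoid the double points, and let $N_1,N_2$ be thin tubular neighborhoods of them. Their framings have Maslov index $2-k$, and the parity of this index determines whether they are orientable. So we can identify each $N_i$ with $N$, matching the oriented cores and, up to homotopy, the framings. With two copies $Z_1,Z_2$ of $Z$, define
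\[
L=\bigl(Y\setminus\Int(N_1\cup N_2)\bigr)\cup Z_1\cup Z_2 .
\]
Let $\psi\colon L\to Y$ be $\psi_Z$ on each $Z_i$ and the identity elsewhere.

By van Kampen's theorem, $\psi$ and the inclusion $Y\setminus\Int(N_1\cup N_2)\to L$ are isomorphisms on $\pi_1$. The loop $a$ has infinite order, since $\beta(a)\ne0$. So the preimages of $N_i$ and $Z_i$ in the universal covers of $Y$ and $L$ are disjoint unions of copies of the universal covers of $N$ and $Z$. By Lemma \ref{lem:Z} and the Mayer--Vietoris sequence, $\psi$ is an equivalence away from $2$.

Rescale $\iota$ along the cotangent fibers so that it fits into thin Weinstein neighborhoods of $g(N_1)$ and $g(N_2)$. Replacing each $g|_{N_i}$ by $\iota$ gives a Lagrangian immersion $F\colon L\to\C^n$. Its Maslov class is $\psi^*\mu$, because this holds outside the $Z_i$. In particular $w_1(L)=\psi^*w_1(Y)$. If $Y$ is oriented, then so is $L$, and $\psi$ has degree one.

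We claim that $I(F)=0$. If $n$ is even and $Y$ is orientable, this follows from \eqref{eq:chi}, since $\chi(L)=\chi(Y)=0$. In the other cases $I$ is a count modulo $2$. The double points of $F$ are those of $g$ together with two copies of those of $\iota$, so $I(F)=I(g)=0$. This is the reason for using two copies of $Z$.

Consider the copy of $P$ in $Z_1$. Over it the framing of $F$ is homotopic to that of $j$. The class $\psi^*\beta$ is positive on $a_0$ and vanishes on loops in $Q$, so it restricts on $\Sigma$ to a positive multiple of $[d\theta]$. Theorem \ref{thm:hP} gives the required embedding.\qed

\subsection{Proofs of the corollaries}\label{ssec:proofcors}
Suppose that $Y$ is orientable, has $b_1(Y)>0$, and has a totally real immersion with $I=0$. Its Maslov class is even, so by Lemma \ref{lem:twist} we may take it to be zero. Theorem \ref{thm:main} then applies with any $\beta\ne0$, and shows:
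\begin{itemize}
\item[$(*)$] $Y$ is equivalent away from $2$ to an orientable Lagrangian with vanishing Maslov class.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor:class}]
That (1) implies (2) follows from Gromov's theorem. Orientability and $b_1$ are detected by rational homology, so for the converse we may assume that $Y$ itself is a totally real submanifold, with Maslov class $\mu$. The orientable case is $(*)$. If $b_1(Y)\ge2$, there is a loop $a$ which is non-zero in real homology and has $\mu(a)=0$, and we choose $\beta$ with $\beta(a)>0$. If $Y$ is non-orientable and $b_1(Y)=1$, then $n\ge6$ and $\mu$ is an odd multiple of a generator of $H^1(Y;\Z)$. By Lemma \ref{lem:twist} we may pass to an immersion with $I=0$ for which $\mu$ is a generator. Take $\beta=-\mu$ and a loop $a$ with $\mu(a)=-1$. In each case \eqref{eq:loop} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
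The conditions are necessary by Poincar\'e duality, \eqref{eq:chi} and Gromov's theorem. They imply that $b_{n/2}$ is even. So the $b_j$ are the Betti numbers of a connected sum $Y$ of products of two spheres. This manifold is stably parallelizable, so it has a Lagrangian immersion, and $I=0$ by \eqref{eq:chi}. Now apply $(*)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maslov}]
Both $T^n$ and $S^1\times S^{n-1}$ have Lagrangian embeddings \cite{ALP}, so (1) and (2) follow from $(*)$.

For (3), there is a closed hyperbolic $n$-manifold with $b_1>0$ \cite{Millson}, and it has a stably parallelizable finite cover $Y_0$ \cite{Sullivan}. Let $g_0$ be a self-transverse Lagrangian immersion of $Y_0$. A primitive class in $H^1(Y_0;\Z)$ defines a connected double cover $Y\to Y_0$ and a real line bundle $\ell$ with $w_1(\ell)^2=0$. Let $g$ be the composite immersion of $Y$. Push $g$ in the normal direction by a generic section of $TY_0\otimes\ell$. The result has four double points for each double point of $g_0$, and one for each zero of the section. So $I(g)\in\Z/2$ is given by $w_n(TY_0\otimes\ell)=w_1(\ell)^n=0$, and $(*)$ applies to $Y$.
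\end{proof}

\subsection{Proof of Proposition \ref{prop:sharp}}\label{ssec:sharp}
Let $n=3$ or $4$, and let $Y$ be the mapping torus of an element of $SL_{n-1}(\Z)$, acting on $T^{n-1}$, which has no root of unity as an eigenvalue. Then $Y$ is aspherical and parallelizable, and $b_1(Y)=1$. It has a totally real embedding into $\C^n$ \cite{Audin,Forstneric}. No non-trivial element of $\Gamma=\pi_1(Y)$ has a centralizer of finite index.

Suppose that a closed Lagrangian $L\subset\C^n$ is equivalent to $Y$ away from $2$. Then $L$ is orientable and $\pi_2(L)$ is a torsion group. We have $H^i(\Gamma;\Z\Gamma)=0$ for $i<n$. So Poincar\'e duality gives $H_{n-1}(\wt L)=H^1(\Gamma;\Z\Gamma)=0$ for the universal cover $\wt L$. If $n=4$, it also shows that $H_2(\wt L)=H^2(L;\Z\Gamma)$ injects into $\operatorname{Hom}_{\Z\Gamma}(\pi_2(L),\Z\Gamma)=0$. Thus $L$ is aspherical and homotopy equivalent to $Y$, and hence spin. This contradicts the theorem of Fukaya and Irie quoted in the introduction.

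Finally, a map which becomes an equivalence after inverting an odd integer is an isomorphism on rational and on mod $2$ cohomology. By Wu's formula it preserves Stiefel--Whitney classes. If Theorem \ref{thm:main} held for such maps, then taking $Y=S^1\times S^{n-1}$ and $\mu=0$ would give a spin Lagrangian with $H^2(L;\Q)=0$ and vanishing Maslov class. This contradicts \cite[Theorem K]{FOOO}.\qed

\begin{thebibliography}{99}

\bibitem{Audin} M.~Audin, \emph{Fibr\'es normaux d'immersions en dimension double, points doubles d'immersions lagrangiennes et plongements totalement r\'eels}, Comment. Math. Helv. \textbf{63} (1988).

\bibitem{ALP} M.~Audin, F.~Lalonde and L.~Polterovich, \emph{Symplectic rigidity: Lagrangian submanifolds}, in Holomorphic curves in symplectic geometry, Progr. Math. \textbf{117}, Birkh\"auser, 1994.

\bibitem{BST} F.~Bourgeois, J.~Sabloff and L.~Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. \textbf{15} (2015).

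\bibitem{CM} K.~Cieliebak and K.~Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. \textbf{212} (2018).

\bibitem{DR} G.~Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. \textbf{14} (2016).

\bibitem{DRG} G.~Dimitroglou Rizell and R.~Golovko, \emph{Legendrian submanifolds from Bohr--Sommerfeld covers of monotone tori in $\C P^2$}, arXiv:1901.08415.

\bibitem{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy and I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{EGH} Y.~Eliashberg, A.~Givental and H.~Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume, Part II (2000).

\bibitem{EMi} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. \textbf{48}, Amer. Math. Soc., 2002.

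\bibitem{EM} Y.~Eliashberg and E.~Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{Etnyre} J.~Etnyre, \emph{Legendrian and transversal knots}, in Handbook of knot theory, Elsevier, 2005.

\bibitem{Forstneric} F.~Forstneri\v{c}, \emph{On totally real embeddings into $\C^n$}, Exposition. Math. \textbf{4} (1986).

\bibitem{Fukaya} K.~Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006.

\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. \textbf{46}, 2009.

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985).

\bibitem{Gpdr} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

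\bibitem{HL} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).

\bibitem{Irie} K.~Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. \textbf{13} (2020).

\bibitem{Joyce} D.~Joyce, \emph{On counting special Lagrangian homology $3$-spheres}, Contemp. Math. \textbf{314} (2002).

\bibitem{Lees} J.~A.~Lees, \emph{On the classification of Lagrange immersions}, Duke Math. J. \textbf{43} (1976).

\bibitem{LS} Y.~Lekili and N.~Sheridan, \emph{Rigidity, flexibility, and a sign error}, arXiv:2610.30976.

\bibitem{Li} S.~Li, \emph{The topology of Lagrangian submanifolds via open-closed string topology}, arXiv:2604.08481.

\bibitem{Millson} J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976).

\bibitem{Milnor} J.~Milnor, \emph{Infinite cyclic coverings}, in Conference on the topology of manifolds, Prindle, Weber \& Schmidt, 1968.

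\bibitem{Mironov} A.~Mironov, \emph{New examples of Hamilton-minimal and minimal Lagrangian manifolds in $\C^n$ and $\C P^n$}, Sb. Math. \textbf{195} (2004).

\bibitem{Murphy} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem{Polterovich} L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem{Sullivan} D.~Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric topology, Academic Press, 1979.

\bibitem{Viterbo} C.~Viterbo, \emph{A new obstruction to embedding Lagrangian tori}, Invent. Math. \textbf{100} (1990).

\bibitem{Yoshiyasu} T.~Yoshiyasu, \emph{On Lagrangian embeddings of closed non-orientable $3$-manifolds}, arXiv:1902.05289.

\end{thebibliography}

\end{document}
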